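\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\G}{{\mathcal G}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\avg}{\operatorname{avg}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Asymptotic stability of periodic Degasperis--Procesi waves]{Asymptotic stability of smooth periodic traveling waves in the Degasperis--Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth periodic traveling wave of the Degasperis--Procesi (DP) equation is nonlinearly asymptotically stable on the real line. The perturbation is an arbitrary function in $H^3(\R)$, of any size, for which the momentum stays nonnegative. The solution converges locally to the translates of the original wave, uniformly in a cone around the ray along which the wave travels. We also describe the solution on the whole line. It resolves into the wave, with a slowly varying phase, and localized defects. Each eigenvalue of the Lax operator in a spectral gap carries a defect, whose velocity we compute. The proof develops a Weyl theory for the non-self-adjoint third-order Lax operator, shows that all long-time limits are reflectionless, and identifies these limits by a rigidity theorem.
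\end{abstract}

\section{Introduction}

The Degasperis--Procesi (DP) equation
\begin{equation}\label{DP}
u_t-u_{txx}+4uu_x=3u_xu_{xx}+uu_{xxx}
\end{equation}
is an integrable equation \cite{dp,dhh} which, like the Camassa--Holm (CH) equation, describes shallow water waves of moderate amplitude \cite{CL}. Its smooth periodic traveling waves $u(t,x)=\phi(x-ct)$ with $c>0$ satisfy $0<\phi<c$ and
\begin{equation}\label{profile}
(c-\phi)^3(\phi-\phi'')=a,\qquad (\phi')^2-\phi^2+\frac{a}{(c-\phi)^2}=b .
\end{equation}
They exist for $(a,b)$ in the open region found in \cite[Lemma 2.1]{GP}. For such $(a,b)$ one has $a>0$, and the level set (\ref{profile}) in the half-plane $\phi<c$ consists of one periodic orbit and one orbit on which $\phi$ is unbounded below. Throughout the paper, $\phi$ is any of these nonconstant waves, translated so as to be even. We denote its period by $L$ and its momentum by $\mu:=\phi-\phi''>0$.

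Geyer and Pelinovsky \cite{GP} gave a criterion for the spectral stability of $\phi$ under $L$-periodic perturbations. They verified it for waves of small amplitude and checked it numerically for others. Criteria for orbital stability under $L$-periodic perturbations appear in \cite{GMNP} for the CH equation and in \cite{EJ} for the $b$-family. These results do not tell us what becomes of a wave train that is disturbed locally.

For dispersive equations this question is known to be hard \cite{BMR}, and it is best understood for the Korteweg--de Vries (KdV) equation. Linear asymptotic stability of cnoidal waves was proven in \cite{Rod}, and their nonlinear stability under localized perturbations only recently in \cite{BdR}. Long-time asymptotics for short-range perturbations of finite-gap solutions were derived by Riemann--Hilbert methods in \cite{MT}, following work on the Toda lattice \cite{KT}. For the DP equation, the asymptotic results known to us concern constant backgrounds; see \cite{BS} for the Riemann--Hilbert approach and \cite{DJL} for the linear asymptotic stability of smooth solitary waves. The nonlinear result for CH solitary waves is in \cite{CLLW}.\\

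{\em Our aim is to determine the long-time behavior of every smooth periodic DP wave under localized perturbations of arbitrary size.}\\

In terms of $m:=u-u_{xx}$, equation (\ref{DP}) reads $m_t+um_x+3u_xm=0$. It is the compatibility condition for the Lax pair \cite{dhh}
\begin{equation}\label{Lax}
\Psi_x=A\Psi,\qquad \Psi_t=V_0\Psi,\qquad \Psi=(\psi,\psi_x,\psi_{xx})^T,
\end{equation}
where $z\in\C\setminus\{0\}$ is the spectral parameter,
\begin{equation}\label{AV}
A=\begin{pmatrix}0&1&0\\0&0&1\\-zm&1&0\end{pmatrix},\qquad
V_\xi=\begin{pmatrix}z^{-1}+u_x&\xi-u&-z^{-1}\\ u&0&\xi-u\\ u_x-zm(\xi-u)&\xi&-u_x\end{pmatrix}.
\end{equation}
The matrix $V_\xi=V_0+\xi A$ generates the evolution in the frame of speed $\xi$. Its characteristic polynomial is
\begin{equation}\label{charpoly}
\Omega^3-z^{-1}\Omega^2-\big[u_x^2-u^2+\xi^2+m(\xi-u)\big]\Omega+\xi^2z^{-1}+zm(\xi-u)^3 .
\end{equation}
For $u=\phi$ and $\xi=c$, it reduces by (\ref{profile}) to
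\begin{equation}\label{cubic}
\Omega^3-z^{-1}\Omega^2-(b+c^2)\Omega+c^2z^{-1}+az .
\end{equation}

The phase of a perturbed wave varies in space and time, so we compare the solution with the translates of $\phi$ locally. We use the distance
\begin{multline*}
d(t,x):=\inf_{\sigma\in\R}\ \sup_{y\in\R}\ e^{-|y|}\Big(|u(t,x+y)-\phi(y-\sigma)|\\
+|u_x(t,x+y)-\phi'(y-\sigma)|\Big).
\end{multline*}
Our first theorem is the asymptotic stability of the wave.

\begin{theorem}\label{thm-stability}
Let $\phi$ be a smooth periodic wave of speed $c$. There is $\delta>0$, depending only on $\phi$, with the following property. Suppose that
\begin{equation}\label{data}
u_0-\phi\in H^3(\R),\qquad m_0:=u_0-u_0''\geq0 .
\end{equation}
Then (\ref{DP}) has a unique global solution with $u(0,\cdot)=u_0$ and $u-\phi(\cdot-ct)\in C([0,\infty),H^3(\R))$, and
$$
\lim_{t\to\infty}\ \sup_{|x-ct|\leq\delta t}d(t,x)=0 .
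$$
Moreover, there is a $C^1$ function $\sigma$ with $\sigma'(t)\to0$ such that, for every $R>0$,
$$
\lim_{t\to\infty}\|u(t,ct+\cdot)-\phi(\cdot-\sigma(t))\|_{C^1([-R,R])}=0 .
$$
\end{theorem}

Since $\min\mu>0$, condition (\ref{data}) holds for all small perturbations in $H^3(\R)$, and it also allows arbitrarily large ones. The limiting wave has exactly the parameters $(a,b,c)$ of the original one.

To describe the solution outside the cone, we need the spectrum of the Lax operator. Let $\G$ (the \emph{gaps}) be the set of $z>0$ for which (\ref{cubic}) has three distinct real roots. Let $\B$ (the \emph{bands}) be the set of $z>0$ for which it has non-real roots. The discriminant of (\ref{cubic}), multiplied by $z^4$, is a cubic polynomial in $z^2$ with constant term $4c^2$ and leading coefficient $-27a^2$. Hence $\G$ is bounded and contains all small $z>0$, and at most three points $z>0$ lie outside $\G\cup\B$.

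We will see that for $z=\lambda\in\G$ the periodic system $\Psi_x=A\Psi$ with $m=\mu$ has three Floquet solutions with exponential growth rates $k_1>k_2>k_3$. They are eigenvectors of $V_c$, and we denote the eigenvalues by $\Omega_1,\Omega_2,\Omega_3$. Set
\begin{equation}\label{velocity}
v(\lambda):=c-\frac{\Omega_1(\lambda)-\Omega_2(\lambda)}{k_1(\lambda)-k_2(\lambda)},\qquad\lambda\in\G .
\end{equation}
We call $\lambda\in\G$ an \emph{eigenvalue} if $\psi'''-\psi'=-\lambda m_0\psi$ has a nonzero solution with $e^{-(k_1+k_2)x/2}\psi\in L^2(\R)$. The set of eigenvalues is denoted by $\Sigma$. Our second theorem gives the resolution of the solution on the whole line.

\begin{theorem}\label{thm-resolution}
Assume (\ref{data}). The set $\Sigma$ is discrete in $\G$, and for each $\lambda\in\Sigma$ there is a function $x_\lambda(t)$ with $x_\lambda(t)/t\to v(\lambda)$ as $t\to\infty$, such that the following holds.
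\begin{itemize}
\item[(a)] For every $\varepsilon>0$ there are a finite set $\Sigma_\varepsilon\subset\Sigma$ and $R_\varepsilon>0$ such that $d(t,x)\leq\varepsilon$ whenever $t\geq 0$, $t+|x|\geq R_\varepsilon$, and $|x-x_\lambda(t)|\geq R_\varepsilon$ for all $\lambda\in\Sigma_\varepsilon$.
\item[(b)] $\liminf_{t\to\infty}d(t,x_\lambda(t))>0$ for every $\lambda\in\Sigma$.
\end{itemize}
In particular, $\sup_{x\in\R}d(t,x)\to0$ as $t\to\infty$ if and only if $\Sigma$ is empty.
\end{theorem}

Thus the radiation disperses uniformly in space, and what survives is the wave together with defects of bounded width. The defects play the role of the solitons on a periodic background in \cite{MT}. We need no weighted decay of the perturbation, we do not assume that $\Sigma$ is finite, and we do not exclude embedded eigenvalues or resonances at the band edges.

The Lax operator in (\ref{Lax}) is of third order and not self-adjoint, and we know of no scattering theory for it on a periodic background. The proof therefore proceeds by compactness and rigidity. It draws on the following earlier ideas.
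\begin{itemize}
\item The spatial problem is the cubic string of Lundmark and Szmigielski \cite{LS}, who exploited its total positivity for finitely many peakons. We express this positivity through an invariant complex cone, in the spirit of \cite{Rugh}. This gives a Weyl theory for all nonnegative, uniformly locally finite measures.
\item Remling \cite{Rem}, building on Breimesser and Pearson \cite{BP}, proved that limits of spatial translates of a Jacobi matrix are reflectionless on its absolutely continuous spectrum. We prove such a statement for space-time translates of a DP solution. The argument is different, and is closer to the trace formula of \cite{DT}. The bound on the spectral density that it needs is a local sum rule of the kind introduced in \cite{DK,Killip}.
\item To identify a limit, we build from its spectral projections a matrix which commutes with the spatial problem, as in finite-gap theory \cite{Nov}; see \cite{HZFQ} for the DP hierarchy. The matrix turns out to be $V_c$.
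\end{itemize}

Several questions are left open. Our method gives no rate of convergence, and it does not decide whether $\sigma(t)$ converges. We show that the limiting profiles of the defects are reflectionless, but we do not derive closed formulas for them. Data with sign-changing momentum are not treated.\\

The sections are arranged as follows. Section \ref{sec-weyl} constructs the Weyl solutions. Section \ref{sec-wave} describes the spectrum of the periodic wave and proves the rigidity theorem. Section \ref{sec-perturbed} treats global existence and the spectrum of the perturbed wave. Section \ref{sec-limits} shows that the long-time limits are reflectionless. Section \ref{sec-defects} locates the defects and completes the proofs of Theorems \ref{thm-stability} and \ref{thm-resolution}.

\section{Weyl solutions}\label{sec-weyl}

A long-time limit of $m$ need not be a function. We therefore work in the set $\M_K$ of nonnegative measures $m$ on $\R$ such that $u:=\frac12e^{-|\cdot|}*m\leq K$. This set is translation invariant, and it is compact and metrizable in the vague topology. We have $|u'|\leq u$. If $m_n\to m$, then $u_n\to u$ locally uniformly and $u_n'\to u'$ in $L^1_{\rm loc}$. The last convergence is locally uniform if $m$ has no atoms.

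The system $\Psi'=A\Psi$ is the equation
\begin{equation}\label{spec}
\psi'''-\psi'=-zm\psi .
\end{equation}
In the variables $(\psi,\psi',\psi''-zu'\psi)$ it has bounded coefficients, which depend continuously on $m$ in $L^1_{\rm loc}$. Its solutions are $C^1$. The second derivative $\psi''$ has locally bounded variation and is taken right-continuous. Convergence statements involving $\psi''$ are meant away from the atoms of the limiting measure.

We write $T(x',x)$ for the transfer matrix from $x$ to $x'$. If $\psi$ solves (\ref{spec}) and $\chi$ solves (\ref{spec}) with $-z$ in place of $z$, then
$$
\langle\psi,\chi\rangle:=\psi''\chi-\psi'\chi'+\psi\chi''-\psi\chi
$$
does not depend on $x$.

Throughout, $\eta:=|\Im z|$ and $\C_\pm$ are the open half-planes. Unless stated otherwise, $z$ ranges over a bounded set. The constants $C$ and $N$ may change from line to line and may depend on this set and on $K$, but not on $m\in\M_K$, $x$, or $t$.

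We use two facts from complex analysis. The first is a form of the maximum principle.

\begin{lemma}\label{lem-max}
Let $F$ be analytic on the closed disc $|z-\lambda|\leq r$ with $\lambda\in\R$. If $|F|\leq M\eta^{-N}$ on its boundary, then $|F|\leq C_NMr^{-N}$ for $|z-\lambda|\leq r/2$.
\end{lemma}

\begin{proof}
Multiply $F$ by $((z-\lambda)^2-r^2)^N$, which has modulus $(2r\eta)^N$ on the boundary, and apply the maximum principle.
\end{proof}

The second fact concerns the class $\mathcal S$ of functions $F(s)$ that are analytic on $\C\setminus(-\infty,0]$, positive on $(0,\infty)$, and satisfy $\Im F\geq0$ on $\C_+$. They have the form $F(s)=F(0)+\beta s+\int\frac{s}{s+\tau}\,d\nu(\tau)$, with $\beta\geq0$ and a nonnegative measure $\nu$ on $(0,\infty)$ \cite[Chapter 6]{SSV}. Hence $F$ is nondecreasing and concave on $(0,\infty)$. For $\theta:=\arg s\in[0,\pi)$, the representation gives
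\begin{equation}\label{S-bounds}
\begin{gathered}
F(0)\cos\tfrac\theta2\leq|F(s)|\leq\frac{F(|s|)}{\cos\frac\theta2},\\
0\leq\arg F(s)\leq\theta,\qquad \Im\frac{F(s)}s\leq F(0)\Im\frac1s .
\end{gathered}
\end{equation}
We always take $s=-z$, and we pass to complex conjugates when $\Im s<0$. Note that $\cos\frac\theta2\geq\eta/(2|z|)$.

\subsection{An invariant cone}

For $\theta\in[0,\pi)$, let $\mathcal C_\theta$ be the closed set of vectors $y\in\C^3$ that can be written as
$$
y_j=|y_j|e^{i\theta_j},\qquad\theta_1\leq\theta_2\leq\theta_3\leq\theta_1+\theta .
$$
If $y,\tilde y\in\mathcal C_\theta$, then the arguments of $y_3\tilde y_1$, $y_2\tilde y_2$, and $y_1\tilde y_3$ differ pairwise by at most $\theta$. Therefore
\begin{equation}\label{pairing}
|y_3\tilde y_1+y_2\tilde y_2+y_1\tilde y_3|\geq\cos\tfrac\theta2\,\big(|y_3\tilde y_1|+|y_2\tilde y_2|+|y_1\tilde y_3|\big).
\end{equation}
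We use the coordinates
$$
y=(\psi,\psi',\psi''-\tfrac12\psi),\qquad \tilde y=(\chi,-\chi',\chi''-\tfrac12\chi),
$$
in which the sum on the left of (\ref{pairing}) is $\langle\psi,\chi\rangle$.

At $z=0$, the solutions of (\ref{spec}) are spanned by $e^x$, $1$, and $e^{-x}$. By roughness of exponential dichotomies \cite{Coppel}, there is an absolute constant $c_0>0$ such that for $|z|<c_0/K$ the solution space splits into three lines with growth rates within $\frac14$ of $1$, $0$, and $-1$. The splitting is analytic in $z$, continuous in $m$, and uniformly $O(z)$-close to the one at $z=0$. The next lemma continues the first line to all $z\notin(0,\infty)$.

\begin{lemma}\label{lem-weyl}
Let $m\in\M_K$, $z\notin(0,\infty)$, and $\theta=\arg(-z)\in[0,\pi)$. If a solution of (\ref{spec}) has $y(x)\in\mathcal C_\theta$, then $y(x')\in\mathcal C_\theta$ for $x'\geq x$. There are a solution $\psi_1$ of (\ref{spec}) and a solution $\chi_1$ of (\ref{spec}) at $-z$, both without zeros and defined up to constant factors, with the following properties.
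\begin{itemize}
\item[(a)] For small $z$, $\psi_1=O(e^{x/2})$ as $x\to-\infty$ and $\chi_1=O(e^{-x/2})$ as $x\to+\infty$.
\item[(b)] The corresponding vectors $y$ and $\tilde y$ lie in $\mathcal C_\theta$ for all $x$.
\item[(c)] The ratios $y_2/y_1$, $y_3/y_1$, $\tilde y_2/\tilde y_1$, $\tilde y_3/\tilde y_1$ belong to $\mathcal S$ as functions of $s=-z$, and equal $1,\frac12,1,\frac12$ at $s=0$. They are continuous in $m$, locally uniformly in $z$. The first two depend only on $m|_{(-\infty,x]}$, and the last two only on $m|_{(x,\infty)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Equation (\ref{spec}) reads
$$
y_1'=y_2,\qquad y_2'=\tfrac12y_1+y_3,\qquad y_3'=\tfrac12y_2+smy_1 .
$$
By the Lie product formula, its forward transfer matrices are limits of products of the maps $y_i\mapsto y_i+\tau y_{i\pm1}$ and $y_3\mapsto y_3+\tau sy_1$ with $\tau\geq0$. Each of these maps moves one argument towards a neighbor in the chain $\theta_1\leq\theta_2\leq\theta_3\leq\theta_1+\theta$. Thus it preserves $\mathcal C_\theta$.

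Replace $m$ by $m1_{(-\ell,\infty)}$, and take the solution equal to $e^x$ for $x\leq-\ell$. It is entire in $s$, lies in $\mathcal C_\theta$, and has positive components for $s\geq0$. The ratios $y_2/y_1$ and $y_3/y_1$ are meromorphic and have nonnegative imaginary part in $\C_+$. Hence they have no poles there, and they belong to $\mathcal S$.

For small $s$, these ratios are bounded uniformly in $m$ and $\ell$, and they converge as $\ell\to\infty$. By concavity and (\ref{S-bounds}), they are locally bounded on $\C\setminus(-\infty,0]$. Vitali's theorem gives convergence on this whole domain, and the limit defines $\psi_1$. The same argument gives continuity in $m$. The solution $\chi_1$ is obtained by the reflection $x\mapsto-x$.
\end{proof}

\subsection{Spectral projections}

For $z\notin(-\infty,0)$, put $\psi_3(x;z):=\chi_1(x;-z)$ and $\chi_3(x;z):=\psi_1(x;-z)$. These solutions are analytic across the positive axis and real on it. We have
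\begin{equation}\label{orth}
\langle\psi_1,\chi_3\rangle=\langle\psi_3,\chi_1\rangle=0 .
\end{equation}
This follows from decay for small $z$, and then from analyticity for all $z\notin\R$.

A direct computation shows that $\psi_2:=\chi_3\chi_1'-\chi_3'\chi_1$ solves (\ref{spec}), and that $\langle\psi_2,\chi_1\rangle=\langle\psi_2,\chi_3\rangle=0$. Let $\Psi_j=(\psi_j,\psi_j',\psi_j'')^T$. We define the matrices $P_j(x;z)$ by
$$
P_j\Psi:=\frac{\langle\psi,\chi_j\rangle}{\langle\psi_j,\chi_j\rangle}\Psi_j\quad(j=1,3),\qquad P_2:=I-P_1-P_3,
$$
and we set
\begin{gather*}
g:=(P_1)_{13}=\frac{\psi_1\chi_1}{\langle\psi_1,\chi_1\rangle},\qquad g_3(z):=(P_3)_{13}=g(-z),\\
w_j:=\frac{\psi_j'}{\psi_j},\qquad r_j:=\frac{\chi_j'}{\chi_j},\qquad H:=w_1-w_2,\qquad f:=\frac{\psi_1}{\psi_2}.
\end{gather*}
For small $z$, the $P_j$ are the projections of the splitting described above. In particular, they are analytic for $|z|<c_0/K$, and $H=1+O(z)$, $r_3=1+O(z)$.

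Both $\psi_1$ and $\psi_2$ lie in the plane $\Pi:=\ker P_3$, which consists of the solutions of
\begin{equation}\label{plane}
\psi''=r_3\psi'-(\chi_3''/\chi_3-1)\psi .
\end{equation}
Thus $(\psi,\psi')$ are coordinates on $\Pi$, and $H'=(r_3-w_1-w_2)H$.

\begin{lemma}\label{lem-proj}
The matrices $P_1$ and $P_3$ are analytic for $z\notin(0,\infty)$ and $z\notin(-\infty,0)$, respectively. For $z\notin\R$, the $P_j$ are complementary projections onto $\Psi_j$ and satisfy $P_j'=[A,P_j]$. Moreover:
\begin{itemize}
\item[(a)] $|g|\leq8|z|^2\eta^{-2}$ for all $z\notin\R$, and $\|P_j\|\leq C\eta^{-1}$ on bounded sets.
\item[(b)] The solution $\psi_2$ has no zeros, and
\begin{equation}\label{H-id}
\frac1H=g\,(r_3-r_1),\qquad w_2=w_3+\frac1{g_3(r_3-r_1)} .
\end{equation}
\item[(c)] The functions $g^{\pm1}$, $H^{\pm1}$, $w_j$, and $\psi_j''/\psi_j$ are bounded by $C\eta^{-N}$.
\item[(d)] For $z\in\C_+$ there are branches $\arg g\in[0,2\pi)$ and $\arg H\in(-2\pi,\pi)$ that are continuous in $(m,x,z)$.
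\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{pairing}) and (\ref{S-bounds}), the sum
\begin{equation}\label{g-sum}
\frac1g=\frac{y_3}{y_1}+\frac{y_2\tilde y_2}{y_1\tilde y_1}+\frac{\tilde y_3}{\tilde y_1}
\end{equation}
has modulus at least $\frac12\cos^2\frac\theta2$. Hence $\langle\psi_1,\chi_1\rangle\neq0$, and the bound on $g$ follows. Together with (\ref{orth}), this proves the first assertions.

To bound $P_1$, it suffices by (\ref{pairing}) to show that $\sum_i|y_i\tilde y_{4-i}|\geq|y||\tilde y|/C$. For $\Re z\leq0$, all components of $y$ are comparable by (\ref{S-bounds}), and so are those of $\tilde y$. For $\Re z\geq0$, relation (\ref{orth}) gives
$$
y_3-r_3y_2+(\chi_3''/\chi_3-\tfrac12)y_1=0 .
$$
The coefficients are functions of class $\mathcal S$ evaluated at $z$, so their moduli lie in $[1/C,C]$. Hence at least two components of $y$ are comparable to $|y|$. The same holds for $\tilde y$. For some $i$, therefore, $|y_i\tilde y_{4-i}|$ is comparable to $|y||\tilde y|$. The bound on $P_3$ follows by reflection, and (a) is proven.

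Let $z\in\C_+$ and $\theta=\pi-\arg z$. The function $r_3$ is of class $\mathcal S$ in $z$, and $-r_1$ is of class $\mathcal S$ in $-z$. The last inequality in (\ref{S-bounds}) gives
$$
\Im\frac{r_3-r_1}{z}\leq-\frac{2\eta}{|z|^2}.
$$
Thus $|r_3-r_1|\geq2\eta/|z|$ and $\arg(r_3-r_1)\in(-\theta,\pi-\theta)$. In particular, $\psi_2=\chi_1\chi_3(r_1-r_3)\neq0$.

Writing $\zeta_j=\chi_j''/\chi_j$, we have $w_2=(\zeta_3-\zeta_1)/(r_3-r_1)$. The relations (\ref{orth}) give
$$
1/g=w_1(r_3-r_1)-(\zeta_3-\zeta_1),\qquad 1/g_3=(\zeta_3-\zeta_1)-w_3(r_3-r_1).
$$
This proves (b). Statement (c) follows from (\ref{S-bounds}), (\ref{plane}), (\ref{H-id}), and (\ref{g-sum}).

The three terms in (\ref{g-sum}) have arguments in a common subinterval of $[-2\theta,0]$ of length $\theta$. This defines a branch $\arg(1/g)\in[-2\theta,0]$. By (\ref{H-id}), we then have $\arg H\in(-\pi-\theta,\theta)$, which proves (d).
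\end{proof}

The next lemma says that $\psi_1$ grows faster than the other solutions. For a closed disc $D\subset\C\setminus\{0\}$ centered on the real axis, $\avg$ denotes the mean value over $\partial D$.

\begin{lemma}\label{lem-dom}
For $x\leq x'$ and $z\notin\R$, we have
\begin{equation}\label{dom}
\|T(x',x)\|\leq C\eta^{-N}|\psi_1(x')/\psi_1(x)| .
\end{equation}
There is $\kappa=\kappa(D,K)>0$ such that $\avg\log|f(x')/f(x)|\geq\kappa(x'-x)-C$.
\end{lemma}

\begin{proof}
Let $\psi$ be a solution for which $y(x)$ is a coordinate vector. This vector belongs to $\mathcal C_\theta$, and hence so does $y(x')$. By (\ref{pairing}) and (\ref{S-bounds}),
$$
\eta^N|y(x')||\chi_1(x')|\leq C|\langle\psi,\chi_1\rangle|\leq C\eta^{-N}|\chi_1(x)| .
$$
Since $\psi_1\chi_1$ is a constant multiple of $g$, Lemma \ref{lem-proj}(c) yields (\ref{dom}).

Applying (\ref{dom}) to $\Psi_2$, we see that the harmonic function $\log|f(x')/f(x)|$ is bounded below by $-C-N|\log\eta|$. This bound is integrable on $\partial D$. At a fixed small $z\in\C_+$, the function equals $\int_x^{x'}\Re H\geq(x'-x)/2$. Harnack's inequality transfers a lower bound of this order to a fixed arc of $\partial D$.
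\end{proof}

\section{Spectrum and rigidity of the periodic wave}\label{sec-wave}

A superscript $0$ marks the objects of Section \ref{sec-weyl} for $m=\mu$. The matrix $V_c$ of the wave is a bounded solution of $V'=[A,V]$. For small $z$ it therefore preserves the growth rates of solutions, and so it commutes with the $P_j^0$. The same is true of the monodromy matrix $M=T(x+L,x)$. By analyticity,
$$
V_c=\sum_j\Omega_j(z)P_j^0,\qquad M=\sum_j\rho_j(z)P_j^0\qquad(z\notin\R),
$$
where the $\Omega_j$ are the roots of (\ref{cubic}). Put $k_j:=L^{-1}\log|\rho_j|$.

Since $zV_c\to P_2^0(0)$ as $z\to0$, we have $z\Omega_2\to1$, while $\Omega_1$ and $\Omega_3$ tend to the two values $\pm c$. The polynomial (\ref{cubic}) is odd in $(\Omega,z)$, and $\mu$ is even. Hence
\begin{equation}\label{symm}
\Omega_j(-z)=-\Omega_{4-j}(z),\qquad k_j(-z)=-k_{4-j}(z).
\end{equation}

\begin{lemma}\label{lem-wave}
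The functions $\Omega_3$, $\Omega_1+\Omega_2$, and $\Delta:=(\Omega_1-\Omega_2)^2$ are analytic for $\Re z>0$. We have $\Delta>0$ on $\G$, $\Delta<0$ on $\B$, and $\Delta=0$ at the remaining positive points. Moreover:
\begin{itemize}
\item[(a)] The $P_j^0$, $\Omega_j$, and $\rho_j$ are analytic across $\G$. They also continue analytically from $\C_+$ across $\B$, where $P_2^0=\overline{P_1^0}$.
\item[(b)] $k_1-k_2\geq\eta/C$ and $k_2-k_3\geq\eta/C$ on bounded sets, and $k_1>k_2>k_3$ on $\G$.
\item[(c)] $\delta_0:=\inf_{\lambda\in\G}|v(\lambda)-c|>0$.
\end{itemize}
\end{lemma}

\begin{proof}
No eigenvalue $\Omega$ of $V_c$ has two independent eigenvectors. Otherwise $V_c-\Omega I$ would have rank one for every $x$. By (\ref{AV}), its second row would then be $-z(c-\phi)$ times its first. This forces $\Omega=z(c-\phi)^2$ for every $x$, which is impossible.

The projection $P_3^0$ is analytic for $\Re z>0$. Hence so are $\Omega_3$ and the trace and discriminant $\Delta$ of $V_c|_\Pi$. By the previous paragraph, $\Omega_3$ is not an eigenvalue of $V_c|_\Pi$. So for $z>0$, $\Delta$ has the sign of the discriminant of (\ref{cubic}). Where $\Delta\neq0$, we have
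$$
P_1^0-P_2^0=\frac{2V_c-(\Omega_1+\Omega_2)I}{\Omega_1-\Omega_2}\,(I-P_3^0).
$$
The denominator is real on $\G$ and imaginary on $\B$, and (a) follows.

By (\ref{dom}) and (\ref{symm}), the harmonic functions $k_1-k_2$ and $k_2-k_3$ are nonnegative in $\C_\pm$. They tend to $1$ at $z=0$, and they are harmonic across $\G$. Harnack's inequality and the minimum principle give (b).

Finally, $V_c|_\Pi$ is never scalar and commutes with $M|_\Pi$. Hence $M|_\Pi=\alpha I+\beta V_c|_\Pi$, with $\alpha$ and $\beta$ continuous in $z>0$. On the part of $\G$ away from $z=0$, this gives
$$
k_1-k_2\leq C|\rho_1-\rho_2|\leq C|\Omega_1-\Omega_2| .
$$
As $z\to0$, we have $k_1-k_2\to1$ and $|\Omega_1-\Omega_2|\to\infty$. This proves (c).
\end{proof}

We call $m\in\M_K$ \emph{reflectionless} if, for every $x\in\R$,
\begin{equation}\label{refl}
\arg H(x;\lambda+i0)=-\frac\pi2\qquad\text{for almost every }\lambda\in\B .
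\end{equation}
The following rigidity result characterizes the wave by its spectral properties.

\begin{lemma}\label{lem-rigid}
Let $m\in\M_K$ be reflectionless. Suppose that $g(x;\cdot)$ extends analytically to $\C_+\cup\G\cup\C_-$ for every $x$. Then $u$ is a translate of $\phi$.
\end{lemma}

\begin{proof}
We combine the eigenvalues of the wave with the projections of $m$:
$$
V:=\sum_j\Omega_j(z)P_j(x;z),\qquad\gamma:=V_{13}=(\Omega_1-\Omega_2)g+(\Omega_3-\Omega_2)g_3 .
$$
For each $z\notin\R$, the matrix $V$ is a bounded solution of $V'=[A,V]$, and its characteristic polynomial is (\ref{cubic}).

\emph{Step 1: $\gamma=-1/z$.} By (\ref{symm}), $\gamma$ is odd in $z$. It has a simple pole at $z=0$ with residue $(P_2(0))_{13}=-1$, and it is analytic across $\G$ by assumption. Write
\begin{equation}\label{gamma}
\gamma=(\Omega_1-\Omega_2)\big(g+\tfrac12g_3\big)+\big(\Omega_3-\tfrac12(\Omega_1+\Omega_2)\big)g_3 .
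\end{equation}
The second term is analytic for $\Re z>0$. With $G:=1/H$, identities (\ref{H-id}) give $g=g_3G(w_2-w_3)$. Since $G'=(w_1+w_2-r_3)G$, we obtain
$$
g+\tfrac12g_3=g_3\big[\tfrac12G'+(\tfrac12r_3-w_3)G\big].
$$
Here $g_3$, $r_3$, and $w_3$ are analytic for $\Re z>0$.

By (\ref{refl}), the bounded harmonic function $\arg H$ is constant on $\B$. By Schwarz reflection, $G$ continues analytically from $\C_+$ across $\B$, with imaginary values on $\B$. So does $\Omega_1-\Omega_2$. Their product is real on $\B$, and is therefore analytic on $\C_+\cup\B\cup\C_-$.

The difference quotients of this product in $x$ are bounded by $C\eta^{-N}$. By Lemma \ref{lem-max} and Vitali's theorem, $(\Omega_1-\Omega_2)G'$ is also analytic across $\B$. Hence so is $\gamma$.

Let $e>0$ be one of the remaining points. Near $e$, the first term in (\ref{gamma}) is bounded by $C|z-e|^{1/2}\eta^{-1}$, by Lemmas \ref{lem-proj}(a) and \ref{lem-wave}. Lemma \ref{lem-max}, applied on discs of radius comparable to their distance from $e$, improves this to $C|z-e|^{-1/2}$. So the singularity at $e$ is removable. By oddness, $\gamma+1/z$ is entire.

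At infinity, (\ref{cubic}) gives $\Omega_j=O(|z|^{1/3})$, so that $|\gamma|\leq C|z|^{7/3}\eta^{-2}$. Lemma \ref{lem-max} improves this to $\gamma=O(|z|^{1/3})$. Thus $\gamma+1/z$ is an odd constant, that is, zero.

\emph{Step 2: $V=V_\xi$ for some $\xi=\xi(z)$.} The entries $V_{12}$, $V_{13}$, and $V_{23}$ are continuous in $x$, so their products with the measure $m$ are defined. Put $\beta:=V_{12}$. The first row of $V'=[A,V]$ gives
$$
V_{21}=V_{11}'+m,\qquad V_{22}=\beta'+V_{11}-z^{-1},\qquad V_{23}=\beta .
$$
The second row gives
$$
V_{31}=V_{21}'-zm\beta,\qquad V_{32}=V_{22}'+V_{21}+\beta,\qquad V_{33}=\beta'+V_{22}.
$$
Since $\operatorname{tr}V=z^{-1}$, we find $V_{11}=z^{-1}-\beta'$, $V_{22}=0$, and $V_{32}=m-\beta''+\beta$.

The $(3,2)$ entry of the equation is $V_{32}'+V_{31}+V_{33}=V_{22}-zm\beta$, and it reduces to $2V_{32}'=0$. Hence $V_{32}=\xi$ is independent of $x$. Since $\beta$ is bounded, $\beta=\xi-u$. Substituting back, we get $V=V_\xi$.

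\emph{Step 3: conclusion.} We compare (\ref{charpoly}) with (\ref{cubic}) for almost every $x$, with $m(x)$ the density of the absolutely continuous part of $m$. By the coefficient of $\Omega$, the continuous function $\xi(z)$ solves a quadratic equation that does not involve $z$. So $\xi$ is constant on $\C_+$.

The constant terms then give $\xi^2=c^2$ and $m(\xi-u)^3=a$. Since $u\geq0$ and $a>0$, we have $\xi=c$ and $u<c$ almost everywhere. The coefficient of $\Omega$ now gives
$$
(u')^2-u^2+\frac a{(c-u)^2}=b .
$$
Thus $c-u$ is bounded below by a positive constant. Since $V_{31}$ is a function, $m$ has no singular part. So $u$ is a smooth nonnegative solution of (\ref{profile}) on $\R$, and it is a translate of $\phi$.
\end{proof}

\section{Spectrum of the perturbed wave}\label{sec-perturbed}

From now on we assume (\ref{data}), and constants may depend on $\phi$ and $u_0$. We write $p=(t,x)$ with $t\geq0$. The objects of Section \ref{sec-weyl} for $m(t,\cdot)$ at the point $x$ are denoted by $P_j(p;z)$, $H(p;z)$, and so on.

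\subsection{Global existence and isospectrality}

\begin{lemma}\label{lem-global}
The solution is global, and $m(t,\cdot)\in\M_K$ for all $t\geq0$, with $K\leq C\|u_0\|_{L^\infty}$. The system (\ref{Lax}) has a transfer matrix $T(p',p)$, which is analytic in $z\neq0$ and real for real $z$. It satisfies
\begin{equation}\label{iso}
P_j(p')=T(p',p)P_j(p)T(p,p'),\qquad\|T(p',p)\|\leq e^{C(1+|p'-p|)},
\end{equation}
where the bound is locally uniform in $z\neq0$.
\end{lemma}

\begin{proof}
The difference $\tilde u=u-\phi(x-ct)$ solves
$$
\tilde u_t+u\tilde u_x=-\phi'\tilde u-\tfrac32\partial_x(1-\partial_x^2)^{-1}(\tilde u^2+2\phi\tilde u).
$$
All derivatives of $\phi$ are bounded, so the standard local theory for the DP equation (see \cite{EY}) applies to this transport equation. It gives a unique local solution $\tilde u\in C_tH^3\cap C_t^1H^2$, which persists as long as $\|u\|_{W^{1,\infty}}$ stays bounded. Along the flow $X_t=u(t,X)$, the quantity $m(t,X)X_x^3$ is constant. Hence $m\geq0$ and $|u_x|\leq u$.

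The matrices $A$ and $V_0$ are continuous, and $A_t-(V_0)_x+[A,V_0]=0$ holds in $L^2_{\rm loc}$. So $T$ exists. On compact time intervals $V_0$ is bounded, and thus the evolution preserves the growth rates of solutions as $x\to\pm\infty$. This proves the identity in (\ref{iso}) for small $z$, and by analyticity for all $z\notin\R$.

At $t=0$, the $P_j$ are analytic for $|z|<z_0:=c_0/\|u_0\|_{L^\infty}$. By (\ref{iso}), $g(p;\cdot)$ is analytic in the same disc for every $p$. The bound $|g|\leq8|z|^2\eta^{-2}$, Lemma \ref{lem-max}, and Cauchy's estimate give $|\partial_zg(p;0)|\leq C/z_0$, with an absolute constant $C$.

On the other hand, $(\psi_1''/\psi_1)'=w_1(1-\psi_1''/\psi_1)+sm$. Differentiation at $s=0$ gives
$$
\partial_s\frac{y_3}{y_1}=\int_{-\infty}^xe^{x'-x}m(x')\,dx',\qquad
\partial_s\frac{\tilde y_3}{\tilde y_1}=\int_x^\infty e^{x-x'}m(x')\,dx' ,
$$
where the second formula follows by reflection. The middle term of (\ref{g-sum}) is nondecreasing in $s$. Hence $2u\leq\partial_s(1/g)=4\partial_zg$ at $z=0$. This gives the uniform bound on $u$, and with it global existence.

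Finally, $\|A\|+\|V_0\|\leq C(1+m)$, and the integrals of $m$ over unit intervals in $x$ are bounded. By Fubini's theorem, each unit interval contains a point $x_*$ with $\int_t^{t'}m(\tau,x_*)\,d\tau\leq C|t'-t|$. Joining $p$ to $p'$ through such a line $x=x_*$ gives the bound in (\ref{iso}).
\end{proof}

By (\ref{iso}), we may normalize $\Psi_1$ and $\Psi_2$ to solve both equations (\ref{Lax}), with $\psi_1=\psi_2=1$ at the origin $p=0$. The first row of $V_0$ and (\ref{plane}) give
\begin{equation}\label{dlogf}
\partial_x\log f=H,\qquad\partial_t\log f=-(u+z^{-1}r_3)H .
\end{equation}
By (\ref{iso}) and Lemma \ref{lem-proj}(c), we also have, on compact subsets of $\C\setminus\{0\}$,
\begin{equation}\label{f-crude}
\big|\log|f(p)|\big|\leq C(1+|p|+|\log\eta|).
\end{equation}

\subsection{The gaps}

\begin{lemma}\label{lem-gaps}
For every $p$, the matrix $P_1(p;\cdot)$ is meromorphic on $\C_+\cup\G\cup\C_-$. Its poles are simple and form the set $\Sigma$. The residue $Z_\lambda(p)$ at $\lambda\in\Sigma$ has rank one, and $Z_\lambda^2=P_3Z_\lambda=Z_\lambda P_3=0$ at $z=\lambda$.
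\end{lemma}

\begin{proof}
By (\ref{iso}), we may take $t=0$. Fix $\lambda\in\G$ and $k=\frac12(k_1+k_2)(\lambda)$. By Lemma \ref{lem-wave}, for $z$ near $\lambda$ the periodic system for $e^{-kx}\Psi$ has an exponential dichotomy with a one-dimensional unstable space. Since $m_0-\mu\to0$ at infinity, the perturbed system has dichotomies on both half-lines, which depend analytically on $z$ \cite{Coppel}.

For non-real $z$, (\ref{dom}) shows that no solution decays faster than $\Psi_1$ as $x\to-\infty$. So $\Psi_1$ spans the unstable line on $(-\infty,0]$. Similarly, $\langle\cdot,\chi_1\rangle$ annihilates the stable plane on $[0,\infty)$. Hence $\psi_1$ and $\chi_1$ can be chosen analytic and nontrivial for all $z$ near $\lambda$.

The poles of $P_1$ are then the zeros of $\langle\psi_1,\chi_1\rangle$. These are the points where the unstable line lies in the stable plane, that is, the eigenvalues. The poles are simple by Lemma \ref{lem-proj}(a). The remaining claims follow from $P_1^2=P_1$ and $P_1P_3=P_3P_1=0$.
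\end{proof}

\subsection{The bands}

The square integrability of $m_0-\mu$ enters through the following Szeg\H{o}-type condition.

\begin{lemma}\label{lem-szego}
At $p=0$, the functions $\log|\Im w_1(\lambda+i0)|$ and $\log|\Im r_1(\lambda+i0)|$ are locally integrable on $\B$.
\end{lemma}

\begin{proof}
By reflection, it suffices to treat $w_1$. Let $I=[\lambda_1,\lambda_2]\subset\B$, and let $U\subset\C_+$ be the open half-disc with diameter $I$. By Lemma \ref{lem-wave} and reflection, the $P_j^0$ extend continuously to $\overline U$ and to $-\overline U$.

On $I$, the vectors $\Psi_1^0$ and $\overline{\Psi_1^0}$ span $\Pi$. Therefore $\psi_1^0\neq0$ and $\Im w_1^0\neq0$ there. With $\psi_1^0(0)=1$, the function $|\psi_1^0|e^{-k_1x}$ is bounded above and below by positive constants on $\pm\overline U$.

Put $q:=(m_0-\mu)1_{[-\ell,0]}$ and $m_\ell:=\mu+q\geq0$. Let $\psi$ be the solution for $m_\ell$ that equals $\psi_1^0$ for $x\leq-\ell$. It is the Weyl solution $\psi_1$ of $m_\ell$. Put $w^\ell:=\psi'/\psi$ and
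$$
\Lambda(z):=\int_{-\ell}^0(w^\ell-w_1^0)\,dx,\qquad\text{so that}\quad e^{\Lambda(z)}=\psi(0;z).
$$
All the bounds below are uniform in $\ell$.

\emph{Step 1.} We claim that, for $z\in\pm\overline U\setminus\R$,
\begin{equation}\label{second-order}
\Big|\Lambda(z)+z\int qg^0\,dx\Big|\leq C\eta^{-N}.
\end{equation}
Write $P_1^0\Psi=\alpha(x)\Psi_1^0$, so that $\alpha=\langle\psi,\chi_1^0\rangle/\langle\psi_1^0,\chi_1^0\rangle$. Set $\Phi:=\Psi/(\alpha\psi_1^0)$. Its first component is $\Phi_1=\tilde g/g^0$. Here $\tilde g(x)$ is the value at $x$ of the function $g$ for the measure equal to $m_\ell$ on $(-\infty,x]$ and to $\mu$ on $(x,\infty)$. Lemma \ref{lem-proj}(c,d) gives
$$
|\Phi|+|\log\Phi_1|\leq C\eta^{-N}.
$$

Let $Y:=(I-P_1^0)\Phi$ and $e_3=(0,0,1)^T$. Then $\Phi_1=1+Y_1$, $Y=0$ for $x\leq-\ell$, and
\begin{align*}
\alpha'/\alpha&=-zqg^0(1+Y_1),\\
Y'&=(A^0-w_1^0)Y+zq\,\Phi_1(I-P_1^0)(g^0\Phi-e_3).
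\end{align*}
By Lemma \ref{lem-wave}(b), the forward propagator of $A^0-w_1^0$ on the range of $I-P_1^0$ is bounded by $Ce^{-\eta(x-x')/C}$. Young's inequality gives $\|Y\|_{L^2}\leq C\eta^{-N}\|q\|_{L^2}$. Since $\Lambda=\log\alpha(0)+\log\Phi_1(0)$, the Cauchy--Schwarz inequality yields (\ref{second-order}).

\emph{Step 2.} Let $\lambda\in I$ and $\chi(x):=\psi(x;-\lambda)$. The function $\chi$ is real and has no zeros. The solutions $\psi$ and $\bar\psi$ satisfy (\ref{plane}) with $\chi_3=\chi$, so their Wronskian is a constant multiple of $\chi$. For $x\leq-\ell$, all three solutions agree with those of the wave. Hence $\psi$ has no zeros, $\Lambda$ is continuous up to $\pm I$, and
$$
\Im w^\ell(0;\lambda)=\Im w_1^0(0;\lambda)\,\frac{\chi(0)}{|\psi(0;\lambda)|^2}.
$$
Define
$$
\Theta(z):=\Lambda(z)-\tfrac12\Lambda(-z)+z\int q\,\big(g^0+\tfrac12g_3^0\big)\,dx .
$$
The function $g^0+\frac12g_3^0=\frac12(P_1^0-P_2^0)_{13}$ is purely imaginary on $I$. Therefore
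$$
\log|\Im w^\ell(0;\lambda)|=\log|\Im w_1^0(0;\lambda)|-2\Re\Theta(\lambda),\qquad\lambda\in I .
$$

By (\ref{second-order}), $|\Theta|\leq C\eta^{-N}$ on $\overline U\setminus\R$. The weight $\varpi(z):=((z-\lambda_1)(\lambda_2-z))^N$ is $O(\eta^N)$ on the semicircle. Cauchy's theorem gives $|\int_I\varpi\Theta\,d\lambda|\leq C$, and so
$$
\int_I\varpi\log|\Im w^\ell(0;\lambda)|\,d\lambda\geq-C .
$$

As $\ell\to\infty$, the Herglotz functions $-w^\ell(0;\cdot)$ converge to $-w_1(0;\cdot)$, so their representing measures converge vaguely. The integral $\int_I\varpi\log(d\nu_{\rm ac}/d\lambda)\,d\lambda$ is upper semicontinuous in the measure $\nu$ \cite[Section 5]{KS}. Hence the lower bound holds for $w_1$. The positive part of $\log|\Im w_1|$ is integrable because $-w_1$ is a Herglotz function.
\end{proof}

\section{Long-time limits are reflectionless}\label{sec-limits}

This section contains the dispersive part of the argument. On the bands, $f$ oscillates more and more rapidly in $\lambda$ as $p\to\infty$, and this averages out the reflection.

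\begin{lemma}\label{lem-limit}
Let $p_n=(t_n,x_n)$ and $s_n:=t_n+|x_n|\to\infty$. If $m(t_n,x_n+\cdot)\to m_*$ in $\M_K$, then $m_*$ is reflectionless.
\end{lemma}

\begin{proof}
We may replace $x_n$ by $x_n+x$, so it suffices to prove (\ref{refl}) at $x=0$. We pass to subsequences freely. Fix a compact interval $I\subset\B$ and write $f_n:=f(p_n;\cdot)$.

We will use that a zero-free analytic function with bounded argument in $\C_+$ has finite nonzero boundary values almost everywhere. Its logarithm is bounded in $L^2(I)$ along horizontal lines near the axis. This applies to $w_1$, $r_3-r_1$, and $H$.

\emph{Step 1: boundary values.} At $p=0$ and for almost every $\lambda\in I$, Lemma \ref{lem-szego} and (\ref{H-id}) give
$$
\Im w_1<0,\qquad\Im w_2=\frac{\Im r_1}{g_3|r_3-r_1|^2}>0 .
$$
Both $\log|\Im w_1|$ and $\log\Im w_2$ are integrable on $I$. The vectors $\Psi_1$ and $\overline{\Psi_1}$ form a basis of $\Pi$, so
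\begin{equation}\label{scatter}
\Psi_2=\alpha(\lambda)\overline{\Psi_1}+\beta(\lambda)\Psi_1 .
\end{equation}
Evaluating at $p=0$, we find
$$
\alpha+\beta=1,\qquad\alpha=\frac{H}{2i\Im w_1},\qquad|\alpha|^2-|\beta|^2=-\frac{\Im w_2}{\Im w_1}>0 .
$$
Consequently $\varrho:=\big|\log(|\alpha|+|\beta|)\big|+\big|\log(|\alpha|-|\beta|)\big|$ belongs to $L^1(I)$.

Since $T$ is real, (\ref{scatter}) holds at every $p$ with the same coefficients. It gives
\begin{equation}\label{circle}
|1-\beta f|=|\alpha f|,\qquad\big|\log|f|\big|\leq\varrho,\qquad H=2i(\Im w_1)(1-\beta f).
\end{equation}
Thus $f(p;\lambda)$ lies on the boundary of the closed disc
$$
D_\lambda:=\{\zeta:\ |1-\beta\zeta|\geq|\alpha\zeta|\}.
$$
This disc contains $0$, and $\Re(1-\beta\zeta)>\frac12$ on it. We have $\Im w_1<0$ at every $p$, and $\arg H\in[-2\pi,\pi]$. Hence, with the principal argument on the right,
\begin{equation}\label{argH}
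\arg H(p_n;\lambda+i0)=-\frac\pi2+\operatorname{Arg}\big(1-\beta(\lambda)f_n(\lambda)\big).
\end{equation}

\emph{Step 2: growth of $f_n$ off the axis.} For $z\in\C_+$, define
$$
F_n(z):=\log f_n(z)-\frac1{\pi i}\int_I\frac{\log|f_n(\lambda)|}{\lambda-z}\,d\lambda .
$$
By (\ref{dlogf}), Lemma \ref{lem-proj}(c), and (\ref{circle}), we have $|F_n|\leq Cs_n\eta^{-N}$ on bounded sets.

For fixed $n$, the matrices $T(p_n,0)^{\pm1}$ are bounded near $I$. By (\ref{plane}), the functions $|\log|\psi_j(p_n)||$, $j=1,2$, are bounded there by a constant plus the values of $\log^+(|w_1|+|H|)$ at $0$ and at $p_n$. So $\log|f_n|$ is bounded in $L^2(I)$ along horizontal lines, and it converges to its boundary values in $L^1(I)$. Therefore $\Re F_n(\cdot+i\eta)\to0$ in $L^1(I)$ as $\eta\to0$. By Schwarz reflection, $F_n$ continues analytically across the interior $I^\circ$ of $I$.

By Lemma \ref{lem-max}, $F_n/s_n$ is locally bounded on $\C_+\cup I^\circ\cup\C_-$. Along a subsequence it converges to an analytic function $F$ with $\Re F=0$ on $I^\circ$. We may also assume that $(t_n,x_n)/s_n\to(\tau,\xi)\neq(0,0)$. For small $z\in\C_+$, (\ref{dlogf}) gives
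$$
F(z)=\xi\,(1+O(z))-\tau\,(z^{-1}+O(1)).
$$
So $F$ is not an imaginary constant, and the zeros of $F'$ in $I^\circ$ are isolated.

Let $J\subset I^\circ$ be a compact interval free of these zeros. On $J$, $F'$ is imaginary and nonzero. Hence there are $\kappa,\eta_0>0$ such that, on the rectangle $J\times(0,\eta_0)$ and for all large $n$,
$$
\text{either}\quad\Re F_n\leq-\kappa s_n\eta\quad\text{or}\quad\Re F_n\geq\kappa s_n\eta .
$$

\emph{Step 3: averaging.} Consider the first case. Let
$$
O(z):=\exp\frac1{\pi i}\int_I\frac{\varrho(\lambda)}{\lambda-z}\,d\lambda .
$$
Then $|f_n/O|\leq e^{-\kappa s_n\eta}$ on the rectangle. By Cauchy's theorem, $\int_J(f_n/O)^kQ\,d\lambda\to0$ for every $k\geq1$ and every polynomial $Q$. Thus $(f_n/O)^k\to0$ weak-$*$ in $L^\infty(J)$.

For each $\lambda$, the function $\operatorname{Log}(1-\beta\zeta)$ is analytic near $D_\lambda$ and vanishes at $\zeta=0$. Its Taylor polynomials at the center of $D_\lambda$ converge uniformly on $D_\lambda$. Subtracting their values at $0$, we obtain approximating polynomials without constant term, whose coefficients are measurable in $\lambda$.

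By Egorov's theorem, the convergence is uniform in $\lambda$ outside a subset of $J$ of arbitrarily small measure. We may also assume that $O$ and the coefficients of each polynomial are bounded outside this subset. On the remaining set, each polynomial evaluated at $f_n$ tends weakly to zero. Since $|\operatorname{Arg}(1-\beta f_n)|\leq\pi/2$, it follows from (\ref{argH}) that
\begin{equation}\label{weak}
\arg H(p_n;\cdot+i0)\to-\frac\pi2\qquad\text{weak-$*$ in }L^\infty(J).
\end{equation}

In the second case we exchange the roles of $\Psi_1$ and $\Psi_2$. Writing $\Psi_1=\tilde\alpha\overline{\Psi_2}+\tilde\beta\Psi_2$ with $|\tilde\alpha|>|\tilde\beta|$, we get $H=-2i(\Im w_2)(1-\tilde\beta/f)$. The same argument, applied to $1/f_n$, gives (\ref{weak}) again.

Finally, the uniformly bounded harmonic functions $\arg H(p_n;\cdot)$ converge in $\C_+$ to the function $\arg H(0;\cdot)$ of $m_*$. So their boundary values converge weak-$*$, and (\ref{weak}) proves (\ref{refl}) on $J$. The intervals $J$ cover $I^\circ$ up to a discrete set, and $I$ was arbitrary.
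\end{proof}

\section{Motion of the defects}\label{sec-defects}

It remains to control the poles in the gaps. Fix $\lambda\in\Sigma$ and a closed disc $D$ centered at $\lambda$, with $D\cap\R\subset\G$ and $D\cap\Sigma=\{\lambda\}$. We write $Z=Z_\lambda$ and use the Frobenius norm $|\cdot|$. Constants may now depend on $\lambda$.

Let $Y$ be a constant matrix, and suppose that
$$
X(z):=(z-\lambda)^kP_2(p;z)\,Y\,P_1(p;z)
$$
is analytic on $D$ for some $k\in\{0,2\}$. For $z\notin\R$, write $P_j(p)=\hat\Psi_j(p)\pi_j(p)$, where $\hat\Psi_j:=\Psi_j/\psi_j$ and $\pi_j$ is the first row of $P_j$. Conjugation by $T(p',p)$ sends $\hat\Psi_2(p)\pi_1(p)$ to $(f(p)/f(p'))\hat\Psi_2(p')\pi_1(p')$. By Lemma \ref{lem-proj}, the conjugate of $X(z)$ therefore has norm at most $C\eta^{-N}|Y||f(p)/f(p')|$. The logarithm of this norm is subharmonic on $D$. Hence, at $z=\lambda$,
\begin{equation}\label{subharm}
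|T(p',p)X(\lambda)T(p,p')|\leq C|Y|\exp\big(-\avg\log|f(p')/f(p)|\big).
\end{equation}
If $P_1$ and $P_2$ are exchanged in $X$, the sign in the exponent is reversed. Both estimates also hold for any $m\in\M_K$, with two points of the $x$-axis in place of $p$ and $p'$.

\begin{lemma}\label{lem-localize}
We have
\begin{equation}\label{two-point}
|Z(p)||Z(p')|\leq C\exp\big(-\big|\avg\log|f(p')/f(p)|\big|\big).
\end{equation}
For each $t\geq0$ there is a point $x_\lambda(t)$ such that
\begin{equation}\label{localize}
|Z(t,x_\lambda(t))|\geq1/C,\qquad|Z(t,x)|\leq Ce^{-\kappa|x-x_\lambda(t)|}.
\end{equation}
\end{lemma}

\begin{proof}
Take $k=2$ and $Y=Z(p)^*$. The residue of $P_2$ is $-Z$, and $Z$ has rank one, so $X(\lambda)=-|Z(p)|^2Z(p)$. Conjugation by $T(p',p)$ sends $Z(p)$ to $Z(p')$. Now (\ref{subharm}) and the symmetry between $p$ and $p'$ give (\ref{two-point}).

By Lemma \ref{lem-dom}, it follows that $|Z(t,x)||Z(t,x')|\leq Ce^{-\kappa|x-x'|}$. So the continuous function $|Z(t,\cdot)|$ attains a positive maximum $\nu(t)$ at some point $x_\lambda(t)$. It remains to show that $\inf_t\nu(t)>0$.

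Suppose that $\nu(t_n)\to0$. Along a subsequence, $m(t_n,x_\lambda(t_n)+\cdot)$ converges to some $m_*\in\M_K$. The matrices $P_1-Z/(z-\lambda)$ are analytic near $D$, and uniformly bounded there by Lemma \ref{lem-max}. Hence $P_1$ and $P_2$ for $m_*$ are analytic on $D$.

The matrices $Z(t_n,x_\lambda(t_n)+\cdot)/\nu(t_n)$ have norm at most $1$, with equality at $0$. A subsequence converges to a bounded nonzero solution $\tilde Z$ of $\tilde Z'=[A,\tilde Z]$ for $m_*$ at $z=\lambda$. It satisfies $\tilde Z^2=P_3\tilde Z=\tilde ZP_3=0$.

Apply (\ref{subharm}) to $m_*$ with $k=0$ and $Y=\tilde Z(x)$. With Lemma \ref{lem-dom}, it gives
$$
|(P_2\tilde ZP_1)(x')|\leq Ce^{-\kappa(x'-x)},\qquad x\leq x'.
$$
Letting $x\to-\infty$, we get $P_2\tilde ZP_1=0$. Exchanging $P_1$ and $P_2$ and letting $x\to+\infty$, we get $P_1\tilde ZP_2=0$. Thus $\tilde Z$ is a linear combination of $P_1$ and $P_2$. Since it is nilpotent, it vanishes, which is a contradiction.
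\end{proof}

The next lemma combines rigidity with this localization.

\begin{lemma}\label{lem-ab}
Statements (a) and (b) of Theorem \ref{thm-resolution} hold with the functions $x_\lambda$ of Lemma \ref{lem-localize}.
\end{lemma}

\begin{proof}
By compactness of $\M_K$, we have $d(p_n)\to0$ if and only if every limit point of $m(t_n,x_n+\cdot)$ is a translate of $\mu$.

Suppose that (a) fails for some $\varepsilon$. Since $\Sigma$ is countable, there are points $p_n$ with $d(p_n)>\varepsilon$, $t_n+|x_n|\to\infty$, and $|x_n-x_\lambda(t_n)|\to\infty$ for every $\lambda\in\Sigma$. Let $m_*$ be a limit point of $m(t_n,x_n+\cdot)$. It is reflectionless by Lemma \ref{lem-limit}.

By (\ref{localize}), $Z_\lambda(t_n,x_n+x)\to0$ for every $\lambda\in\Sigma$ and every $x$. By Lemmas \ref{lem-max} and \ref{lem-gaps}, the function $g$ of $m_*$ is analytic across $\G$. Lemma \ref{lem-rigid} shows that $m_*$ is a translate of $\mu$. This contradicts $d(p_n)>\varepsilon$.

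Suppose now that $d(t_n,x_\lambda(t_n))\to0$. Along a subsequence, $P_1$ at these points converges off the real axis to the projection $P_1^0$ of a translate of $\mu$. By Lemma \ref{lem-max}, $(z-\lambda)P_1$ converges on $D$. Since $P_1^0$ is analytic on $D$, the residues tend to zero. This contradicts (\ref{localize}), and proves (b).
\end{proof}

We can now compute the velocities.

\begin{lemma}\label{lem-speed}
For every $\lambda\in\Sigma$, $x_\lambda(t)/t\to v(\lambda)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Put $h:=k_1-k_2$ and $\omega:=\Re(\Omega_1-\Omega_2)$, and fix $z\notin\R$. For the unperturbed wave, $f(t,x)=e^{(\Omega_1-\Omega_2)t}f(0,x-ct)$. By (\ref{dlogf}), the means over a period of $\Re H$ and of $\Re[(u+z^{-1}r_3)H]$ are then $h$ and $ch-\omega$.

For a general $m$, the means of these two functions over $[0,L]$ are continuous on $\M_K$. By Lemma \ref{lem-ab}, the set of $x$ where $d(t,x)$ exceeds a given positive number has measure bounded uniformly in $t\geq0$. So for every $\varepsilon>0$ there is $\ell$ with the following property. At every time, the means of the two functions over any interval of length at least $\ell$ are within $\varepsilon$ of $h$ and $ch-\omega$.

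Average the second equation in (\ref{dlogf}) over $[0,\ell]$, integrate it in time, and then use the first equation at time $t$. This gives
$$
\log|f(t,x)|=h\,(x-ct)+\omega t+O\big(\varepsilon(t+|x|)+\ell\big).
$$
Since $\varepsilon$ is arbitrary, the error is $o(t+|x|)$ for each non-real $z$. By (\ref{f-crude}) and dominated convergence, we may average over $\partial D$. The functions $h$ and $\omega$ are harmonic on $D$, so
$$
\avg\log|f(t,x)|=h(\lambda)\,\big(x-v(\lambda)t\big)+o(t+|x|).
$$

By (\ref{two-point}) and (\ref{localize}), applied with $p=(0,x_\lambda(0))$ and $p'=(t,x_\lambda(t))$, the left side is bounded along $x=x_\lambda(t)$. Since $h(\lambda)>0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-resolution}]
The set $\Sigma$ is discrete by Lemma \ref{lem-gaps}. The other statements are Lemmas \ref{lem-ab} and \ref{lem-speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stability}]
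Global existence is in Lemma \ref{lem-global}. Take $\delta:=\delta_0/2$, with $\delta_0$ from Lemma \ref{lem-wave}(c). By Lemma \ref{lem-speed}, the distance from each $x_\lambda(t)$ to the interval $|x-ct|\leq\delta t$ tends to infinity. Since $\Sigma_\varepsilon$ is finite, Theorem \ref{thm-resolution}(a) gives the first limit.

For the second limit, let
$$
E(t):=\int_0^Lu(t,ct+y)e^{-2\pi iy/L}dy,\qquad E_0:=\int_0^L\phi(y)e^{-2\pi iy/L}dy .
$$
We have $E_0\neq0$, because $\phi$ is even and strictly monotone on $[0,L/2]$. Since $d(t,ct)\to0$, we have $|E(t)|\to|E_0|$. For large $t$, we define a $C^1$ function $\sigma$ by
$$
E(t)/E_0=|E(t)/E_0|\,e^{-2\pi i\sigma(t)/L}.
$$
If $u(t_n,ct_n+\cdot)\to\phi(\cdot-\sigma_*)$ in $C^1_{\rm loc}$, then $\sigma(t_n)\to\sigma_*$ modulo $L$. Every sequence $t_n\to\infty$ has such a subsequence, and the second limit follows.

Finally, the expression
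$$
u_t+cu_x=(c-u)u_x-\tfrac32\partial_x(1-\partial_x^2)^{-1}u^2
$$
vanishes on the translates of $\phi$, and it is continuous under bounded $C^1_{\rm loc}$ convergence. Hence $E'(t)\to0$, and so $\sigma'(t)\to0$.
\end{proof}

\begin{remark}
Formula (\ref{velocity}) can be checked on a constant state $\phi=\phi_*$. There $k_j-k_j^3=\lambda\phi_*$ and $\Omega_j=\phi_*/k_j+(c-\phi_*)k_j$, which gives
$$
(k_1-k_2)^2=\frac{v-4\phi_*}{v-\phi_*}.
$$
This is the known relation between the speed and the decay rate of a smooth solitary wave on the background $\phi_*$; see \cite{DJL}.
\end{remark}

\end{document}
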